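\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathbb B}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bfh}{\mathbf h}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\IR}{IR}
\DeclareMathOperator{\pr}{pr}

\title{Nonvanishing of twisted central $L$-values in almost every weight}
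\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be any fundamental discriminant. We prove that for all but $O_D(K^{199/200})$ of the integers $\ell\le K$ with $(-1)^\ell D>0$, every cuspidal Hecke eigenform of level one and weight $2\ell$ has a nonzero $D$-twisted central $L$-value. Thus the $D$-th Shimura lift is an isomorphism in almost every admissible weight. The main step is to show that a $5$-adic analytic relation between the weight and the eigenvalue of $T_2$ can hold for a cuspform only in a sparse set of weights.
\end{abstract}

\maketitle

\section{Introduction}

For $\ell\ge2$, write $M_{2\ell}(1)\supset S_{2\ell}(1)$ for the modular forms and cuspforms of weight $2\ell$ and level one, and $M^+_{\ell+1/2}(4)\supset S^+_{\ell+1/2}(4)$ for Kohnen's plus spaces \cite{Ko}. Fix a fundamental discriminant $D$, possibly $1$, and call $\ell$ \emph{admissible} if $(-1)^\ell D>0$. For a normalized eigenform $f=\sum a_f(n)q^n\in S_{2\ell}(1)$, this is the condition that $L(f,D,s)=\sum\leg Dn a_f(n)n^{-s}$ has root number $+1$. Let $g=\sum c_g(n)q^n\in S^+_{\ell+1/2}(4)$ correspond to $f$, and let $\mathcal S_D$ be the $D$-th Shimura lift. By Kohnen and Zagier \cite{Ko,KZ},
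\begin{equation}\label{eq:KZ}
\mathcal S_D(g)=c_g(|D|)f,\qquad\text{and}\qquad c_g(|D|)=0\iff L(f,D,\ell)=0 .
\end{equation}

Let $S^{0,D}_{2\ell}(1)$ be the span of the $f$ with $L(f,D,\ell)\neq0$. For odd $D$, Kayath, Lane, Neifeld, Ni and Xue \cite[Theorem 1.2]{KLNNX} showed that this space and its counterpart in weight $\ell+1/2$ are spanned by explicit traces of Rankin-Cohen brackets, denoted $\mathcal F_{D,k,e}$ and $\mathcal G_{D,k,e}$. Their motivation was the folklore conjecture that $S^{0,D}_{2\ell}(1)=S_{2\ell}(1)$ for every $D$ and every admissible $\ell$.

For $D=1$, Luo \cite{Luo} proved nonvanishing for a positive proportion of the eigenforms of large weight, and Balkanova and Frolenkov \cite{BF} obtained the proportion $1/5-o(1)$. Takloo-Bighash \cite{TB} used the brackets to show that $\dim S^{0,D}_{2\ell}(1)$ tends to infinity. Working modulo $2$, Jin \cite{Jin} recently proved the conjecture for $D=1,5,13,29,-3,-11,-19$. Xue \cite{Xue} extended this to explicit families of discriminants with at most two odd prime factors. For general $D$ he showed that at most $\frac98\sqrt{|D|(2\ell+1)}$ eigenforms of weight $2\ell$ have vanishing central value. This leaves open whether, for a general $D$, the conjecture holds in infinitely many weights. Our first main result is that it holds in almost all of them.

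\begin{theorem}\label{thm:main}
Let $D$ be a fundamental discriminant. The number of admissible $\ell\le K$ for which some eigenform $f\in S_{2\ell}(1)$ has $L(f,D,\ell)=0$ is $O_D(K^{199/200})$.
\end{theorem}

Combining this with \eqref{eq:KZ} and \cite[Theorem 1.2]{KLNNX} gives the following.

\begin{corollary}
For all but $O_D(K^{199/200})$ admissible $\ell\le K$, the lift $\mathcal S_D\colon S^+_{\ell+1/2}(4)\to S_{2\ell}(1)$ is an isomorphism. For these $\ell$ and odd $D$, the forms $\mathcal G_{D,k,e}$ span $S^+_{\ell+1/2}(4)$ and the forms $\mathcal F_{D,k,e}$ span $S_{2\ell}(1)$.
\end{corollary}

Our second main result does not mention $L$-functions. Fix an embedding $\overline\Q\subset\mathbb C_5$, and let $|\cdot|$ be the $5$-adic absolute value, except when applied to discriminants. We will see in Lemma \ref{lem:forms} that for every normalized eigenform $f\in M_{2\ell}(1)$,
\begin{equation}\label{eq:lambda}
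a_f(2)=\tfrac32\cdot12^\ell\,\varepsilon_f\bigl(1+5(\lambda_f-\ell^2)\bigr)\qquad\text{with }\varepsilon_f=\pm1,\quad|\lambda_f|\le1 .
\end{equation}
So $f$ defines a point $\xi_f=(\ell,\lambda_f)$ of the bidisc $\B=\{(\ell,\lambda):|\ell|\le5^{1/8},\ |\lambda|\le1\}$.

\begin{theorem}\label{thm:curves}
Let $F\ne0$ be a rigid analytic function on $\B$, defined over a finite extension of $\Q_5$. The number of $\ell\le K$ for which some eigenform $f\in S_{2\ell}(1)$ has $F(\xi_f)=0$ is $O_F(K^{199/200})$.
\end{theorem}

To prove this we restrict modular forms to a circle in the supersingular disc. There the eigenvalue equation for $T_2$ becomes a differential equation close to Mathieu's, and an eigenform gives a solution whose Floquet exponent is a half-integer of size $O(\ell)$. We show that on a curve containing many eigenforms the exponent is a linear function of $\ell$, and that only the Eisenstein families behave in this way.

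Several ideas are borrowed. Passing to a definite quaternion algebra through supersingular points goes back to Serre; see Howe \cite{Ho}. Section \ref{sec:cm} is in the spirit of the Gross-Kohnen-Zagier theorem \cite{GKZ}. Section \ref{sec:exp} is an explicit form of the Frobenius descent and exponents of Christol, Dwork and Mebkhout \cite{CD,CM}, and it removes resonances as in Eliasson \cite{El}. Section \ref{sec:many} combines the determinant method of Jarn\'ik and Bombieri-Pila \cite{BP} with Jensen's inequality. Lemma \ref{lem:ince} adapts Ince's theorem on Mathieu functions \cite{In}.

The paper proceeds as follows. Section \ref{sec:main} deduces both theorems from the later sections. Section \ref{sec:disc} derives the differential equation, and Section \ref{sec:cm} constructs a function $F$ that detects the vanishing of $L(f,D,\ell)$. Section \ref{sec:exp} defines exponents, Section \ref{sec:many} proves linearity, and Section \ref{sec:linear} classifies the resulting curves. Section \ref{sec:discussion} records what remains open.

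Analytic spaces are Berkovich spaces over $\mathbb C_5$, and curves are defined over finite extensions of $\Q_5$. In a $5$-adic identity, $O(\epsilon)$ stands for a term of norm at most $\epsilon$, and $A\equiv B$ with no modulus means $|A-B|<1$. A bar denotes reduction, except where it denotes conjugation in $\Q_{25}$. We write $(x)_n=x(x+1)\cdots(x+n-1)$.

\section{Nonvanishing in almost every weight}\label{sec:main}

Here we prove the two theorems, taking for granted Propositions \ref{prop:F} and \ref{prop:two}.

\begin{definition}
A set of points $\xi_f$, with $f$ cuspidal or not, is \emph{thick} if the number of distinct $\ell\in[K,2K]$ occurring in it is not $O(K^{199/200})$.
\end{definition}

If a finite union is thick, then so is one of its members.

\begin{proof}[Proof of Theorem \ref{thm:curves}]
If the theorem fails, some irreducible component of $F=0$ contains a thick set of cuspforms. By Proposition \ref{prop:two}, at most two irreducible curves in $\B$ contain a thick set. We can name two. Write $2=i\langle2\rangle$ with $i^2=-1$ and $\langle2\rangle\in1+5\Z_5$. The Eisenstein series with $\ell$ even and with $\ell$ odd lie on the curves
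\[
1+5(\lambda-\ell^2)=\frac{\zeta\langle2\rangle^\ell+2\zeta^{-1}\langle2\rangle^{-\ell}}{3\cdot6^\ell},
\]
with $\zeta=1$ and $\zeta=i$ respectively. These are distinct graphs over the disc $|\ell|\le1$. A form on either of them has $a_f(2)=\zeta'2^{2\ell-1}+\zeta'^{-1}$ with $\zeta'^4=1$. For a cuspform this violates Deligne's bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:curves} to the two functions, one for each sign $\varepsilon$, given by Proposition \ref{prop:F}.
\end{proof}

\section{The supersingular disc}\label{sec:disc}

The only supersingular elliptic curve in characteristic $5$ is $y^2=x^3+1$. Let $\pi$ be its Frobenius, so $\pi^2=-5$. After possibly changing the sign of $\pi$, its endomorphism ring is
\[
\mathcal O=\bigl\{\tfrac1{\sqrt{-3}}(\alpha+\beta\pi):\ \alpha,\beta\in\Z[\mu_3],\ \alpha\equiv\beta\bmod\sqrt{-3}\bigr\}.
\]
Its deformation space is a disc, which covers the supersingular disc of $X(1)$ with group $\mu_3$. The period map of Gross and Hopkins \cite[\S23]{GH} records the position of the Hodge line in the constant isocrystal. It is compatible with isogenies, and it maps the subdisc $|E_4|\le5^{-1/2}$ isomorphically onto a disc in $\mathbb P^1$. Put $\varpi=\sqrt{-5}\in\mathbb C_5$. Choose the coordinate $w$ so that this disc is $|w|\le1$ and $\alpha+\beta\pi$ acts by $w\mapsto(\alpha w+\beta\varpi)/(\bar\beta\varpi w+\bar\alpha)$. The isomorphism extends to $|w|\le r_0$ for some $1<r_0<5^{1/24}$.

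A form of weight $2\ell$ is an $\ell$-fold differential. On this disc it is therefore a series in the $e_\nu=w^\nu(dw/w)^\ell$ with $\nu\ge\ell$ and $3\mid\nu$. Let $\pr$ be the projection onto the terms with $3\mid\nu$, and put
\[
\bfh e_\nu=\nu e_\nu,\quad\bfe e_\nu=(\ell+\nu)e_{\nu+1},\quad\bff e_\nu=(\ell-\nu)e_{\nu-1},\quad\sigma e_\nu=(-1)^\nu e_\nu,\quad\iota e_\nu=e_{-\nu}.
\]
Pullback by $g(w)=\tau(w+\beta)/(1+\beta'w)$ is given by
\begin{equation}\label{eq:pullback}
g^*=(1-\beta\beta')^\ell\sum_{i,j\ge0}\beta^i\beta'^j\,w^{j-i}\binom{\bfh-\ell}i\binom{-\bfh-\ell}j\,\tau^{\bfh}.
\end{equation}
The elements of norm $2$ in $\mathcal O$ form the $\mathcal O^\times$-double coset of $\gamma=\frac1{\sqrt{-3}}(1+\pi)$, which acts by $w\mapsto-(w+\varpi)/(1+\varpi w)$. Hence $T_2=3\cdot2^{\ell-1}\pr\gamma^*=\frac32\cdot12^\ell H$, where
\[
H=\cK\sigma,\qquad\cK=\sum_{i\equiv j\bmod3}\varpi^{i+j}w^{j-i}\binom{\bfh-\ell}i\binom{-\bfh-\ell}j .
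\]

Write $\cK=\cK_0+\cK_1$ according to the parity of $i+j$. Regard $\ell$ and $\lambda$ as variables, and define
\[
\kappa=1+5(\lambda-\ell^2),\qquad\cL=\tfrac15\bigl(\cK_0-\kappa-\cK_1(\cK_0+\kappa)^{-1}\cK_1\bigr).
\]
These operators commute with $\iota$. By block elimination, for $\varepsilon=\pm1$ the kernel and cokernel of $H-\varepsilon\kappa$ are those of $\cL$ on the part where $\sigma=\varepsilon$.

Every polynomial in $\bfe,\bff,\bfh,\ell,\lambda$ is a combination of the monomials $\bfe^j\bfh^a\ell^b\lambda^c$ and $\bff^j\bfh^a\ell^b\lambda^c$, to which we give the degree $j+a+b+2c$. For $S\ge1$, giving a monomial of degree $n$ the norm $S^n$ defines a submultiplicative norm $\|\cdot\|_S$.

\begin{lemma}\label{lem:L}
We have $\cL=\bfh^2-\lambda+\mathcal E$, where $\mathcal E$ involves only monomials with $6\mid j$. A monomial of degree $n$ has coefficient $O(\min(1/5,5^{(2-n)/4}))$ in $\mathcal E$. The monomials $\bfe^6$ and $\bff^6$ have the same coefficient $c$, and $|c|=1/5$.
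\end{lemma}

\begin{proof}
The $(i,j)$ term of $\cK$ is $\varpi^{i+j}/i!j!$ times an integral polynomial of degree $i+j$. Let $s$ be the sum of the base $5$ digits of $i$ and of $j$. By Legendre's formula, the term has $\|\cdot\|_{5^{1/4}}\le5^{-s/4}$ and $\|\cdot\|_1\le5^{-(i+j+s)/4}$. If $(i,j)\ne(0,0)$, then $s\ge2$ because $i\equiv j\bmod3$. Also $s\equiv i+j\bmod2$. Hence $\|\cL\|_{5^{1/4}}\le5^{1/2}$ and $\|\cK_1\|_1\le5^{-3/2}$.

The $(1,1)$ term is $5(\bfh^2-\ell^2)$, and the later terms of $\cK_0$ have $\|\cdot\|_1\le5^{-3/2}$. As $\mathcal E$ has coefficients in $\Q_5$, we get $\|\mathcal E\|_1\le1/5$. Finally, the $(0,6)$ term contributes $\varpi^6/(5\cdot6!)$ to $c$, and all other contributions are smaller.
\end{proof}

Put $x=w^6$ and $\partial=x\,d/dx=\bfh/6$. For a Laurent series in $x$, $|\cdot|$ is the Gauss norm on $|x|=1$ unless stated otherwise. We say that $\sum a_jx^j$ has \emph{size} $\epsilon$ if $|a_j|\le\epsilon^{|j|}$ for all $j$, where $|j|$ in an exponent is the real absolute value. Such series form a closed ring. At a point of $\B$, put $R=\max(1,|\ell|)$ and $\epsilon_0=R^6/5<1$.

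\begin{lemma}\label{lem:ode}
We have $\cL=U(\bfh^2+P\bfh+Q)$, where $U\equiv1$ is a convergent series in $\bfh$ and $x^{\pm1}$, and $P,Q$ are analytic on $\B\times\{|x|=1\}$. Moreover:
\begin{enumerate}
\item At each point of $\B$, the series $P$ and $Q+\lambda$ have size $\epsilon_0$ and norm at most $\epsilon_0$.
\item $P(1/x)=-P(x)$ and $Q(1/x)=Q(x)$.
\item If $1<N<R$, then $P$ and $Q$ converge on $|x|=N^2/\epsilon_0$, where $|P|<N$ and $|Q|=N^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\bfe^{6j}=x^j(\ell+\bfh)_{6j}$. Give $\bfh$ any norm in $[1,R]$. By Lemma \ref{lem:L}, the coefficient of $x^{\pm j}$ in $\mathcal E$ is $O(\epsilon_0)$ for $j=0$ and $O(5^{(1-j)/2}\epsilon_0^j)$ for $j\ge1$.

First give $\bfh$ the norm $1$. Right division by $\bfh^2-\lambda$ preserves sizes and does not increase norms. So the usual successive approximation proves Weierstrass preparation, with the bounds in (1). The monic factor is unique, which gives (2).

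Now give $\bfh$ the norm $N$. On the annulus $1\le|x|\le N^2/\epsilon_0$, the operator $\cL-\bfh^2-c\ell^6x$ has norm less than $N^2$. Dividing by $\bfh^2+c\ell^6x$ instead gives (3).
\end{proof}

Our basic object is the system
\begin{equation}\label{eq:system}
\partial Y=AY,\qquad A=\frac16\begin{pmatrix}P/2&1\\-Q&-P/2\end{pmatrix}.
\end{equation}
For $|\ell|\le1$, the series $\rho=\exp(\frac1{12}\int P\,dx/x)$ is $\equiv1$ on $r_0^{-1}\le|w|\le r_0$. Solutions of $\cL\psi=0$ then correspond to solutions $Y=\rho\cdot(\psi,\bfh\psi)^{\mathsf T}$ of \eqref{eq:system}.

\begin{lemma}\label{lem:forms}
Let $f\in M_{2\ell}(1)$ be a normalized eigenform. Then \eqref{eq:lambda} holds. At $\xi_f$, the system \eqref{eq:system} has a solution $Y=\sum_{m\in\frac12\Z}Y_mx^m\ne0$ with
\begin{equation}\label{eq:decay}
|Y_m|\le|Y|\,r_0^{-6\dist(m,I)},\qquad I=[\ell/6,\ell/4]\subset\mathbb R .
\end{equation}
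\end{lemma}

\begin{proof}
Since $\|\cK-1\|_1\le1/5$, the eigenvalue of $H$ on $f$ is $\pm1+O(1/5)$. This is \eqref{eq:lambda}. Let $\psi$ be the part of $f$ on which $\sigma=\varepsilon_f$. Then $\cL\psi=0$. The other part is $(\cK_0+\kappa)^{-1}\cK_1\psi$, which is smaller than $\psi$ on each circle in $r_0^{-1}\le|w|\le r_0$. By the valence formula, $f$ has at most $\ell/2$ zeros in the $w$-disc. So the slopes of $\log|f/e_0|=\log|Y|$, as a function of $\log|w|$, lie in $[\ell,3\ell/2]$. This gives \eqref{eq:decay}.
\end{proof}

\section{CM points and the central value}\label{sec:cm}

The goal of this section is the following result.

\begin{proposition}\label{prop:F}
For each $D$ and each $\varepsilon=\pm1$ there is an analytic function $F\ne0$ on $\B$, defined over a finite extension of $\Q_5$, with the following property. If $\ell$ is admissible, $\varepsilon_f=\varepsilon$ and $L(f,D,\ell)=0$, then $F(\xi_f)=0$.
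\end{proposition}

Throughout the section $\ell$ is admissible. Fix a fundamental discriminant $d\neq1$, prime to $D$, with $dD<-4$ and $5\mid dD$. Let $\chi$ be the corresponding genus character. Let $\Phi_\ell$ be the meromorphic form $\sum\chi([a,b,c])(az^2+bz+c)^{-\ell}$, summed over positive definite forms of discriminant $dD$ and normalized as in \cite{LS}. It vanishes at the cusp. By a \emph{Hecke operator} $T$ we mean a polynomial over $\overline\Q$ in the $T_p$ with $p\ne5$. It acts in half-integral weight through the $T_{p^2}$, and $T(f)$ denotes its eigenvalue on $f$.

\begin{lemma}\label{lem:Phi}
Suppose that $c_{g|T}(|D|)=0$ for all $g\in S^+_{\ell+1/2}(4)$. Then $\Phi=\Phi_\ell|T$ has algebraic coefficients, and
\begin{equation}\label{eq:exact}
\bigl(U_5-\textstyle\leg d55^{\ell-1}\bigr)\Phi=\pm\bigl(5q\tfrac d{dq}\bigr)^{2\ell-1}\Psi
\end{equation}
for a $5$-adic modular form $\Psi$ of weight $2-2\ell$. The constant term of $\Psi$ is a nonzero multiple of $T(E_{2\ell})L_5(\ell,\leg d\cdot\omega^{1-\ell})$, where $L_5$ is the Kubota-Leopoldt function and $\omega$ is the Teichm\"uller character.
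\end{lemma}

\begin{proof}
Apply $T$ to the harmonic Maass form $q^{-|D|}+O(1)$ in the plus space of weight $3/2-\ell$. The principal part of the result is orthogonal to all cuspforms, so the result is a weakly holomorphic form $h=\sum c(n)q^n$. Its coefficients are algebraic with bounded denominators. By L\"obrich and Schwagenscheidt \cite[\S2.2 and Proposition 2.3]{LS}, the $n$-th coefficient of $\Phi$ is
\begin{equation}\label{eq:LS}
\pm\, n^{2\ell-1}\sum_{r\mid n}\leg dr r^{-\ell}c(|d|n^2/r^2).
\end{equation}
Pairing $h$ with Cohen's Eisenstein series \cite{Coh} gives $c(0)\zeta(1-2\ell)=-T(E_{2\ell})L(1-\ell,\leg D\cdot)$.

Put $\ell_j=1-\ell+4\cdot5^j$. The forms $\bigl(h(z)E_4(4z)^{5^j}\bigr)|T_{25}$ have weight $\ell_j+1/2$ and tend $5$-adically to $h|U_{25}$. This limit has no pole, since no polar exponent of $h$ is divisible by $25$. In weight $\ell_j+1/2$, every integral principal part in the plus space belongs to an integral form \cite[Lemma 2.1]{LS}. So $h|U_{25}$ is a limit of forms $g_j\in M^+_{\ell_j+1/2}(4)$.

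Let $\Psi=\lim\mathcal S_d(g_j)$. Its constant term is $\frac12c(0)\lim L(1-\ell_j,\leg d\cdot)$, as claimed. Its $n$-th coefficient is $\sum_{r\mid n,\,5\nmid r}\leg drr^{-\ell}c(25|d|n^2/r^2)$. Comparing with \eqref{eq:LS} gives \eqref{eq:exact}.
\end{proof}

We next locate the poles of $\Phi_\ell$. In the deformation space, a CM point $y$ of discriminant $dD$ is a canonical lift for a ramified quadratic extension of $\Q_5$ \cite{Gr}. It is one of the two fixed points $y,y'$ of its torus, and both lie on $|w|=1$. The map $y\mapsto y'$ is induced by inertia, and $y\mapsto1/y$ is division by the prime above $5$. By genus theory, each of these maps multiplies $\chi$ by a sign independent of $y$. Write $\chi(y')=\varsigma\chi(y)$. By the Skolem-Noether theorem, there are $\alpha\in\{1,i\}$ and $g_y\in(\mathcal O\otimes\Z_5)^\times$ with $g_y(y)=\alpha$ and $g_y(y')=-\alpha$.

Near a CM point, $\sqrt{dD}\,dz/(az^2+bz+c)$ is the logarithmic derivative of the position of the Hodge line relative to the two horizontal eigenlines of the complex multiplication. This description is algebraic on the formal neighborhood of the point. So this form equals $\Omega_y=d\log\frac{w-y}{w-y'}$. Put
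\[
\delta_y=\sum_{\nu\in\Z}\operatorname{Res}_y\Bigl(w^{\ell-1-\nu}\,\frac{\Omega_y^\ell}{dw^{\ell-1}}\Bigr)e_\nu,\qquad v_\ell=\sum_y\chi(y)\delta_y .
\]
Up to a nonzero factor, the terms of $v_\ell$ with $\nu<\ell$ are the principal part of $\Phi_\ell$, expanded on $|w|=r_0$. Define $\delta_\alpha$ in the same way from the pair $(\alpha,-\alpha)$. Then
\begin{equation}\label{eq:v}
\delta_\alpha=2^{\ell-1}\sum_\nu\alpha^{-\nu}\binom{(\ell-\nu)/2-1}{\ell-1}e_\nu,\qquad v_\ell=\frac12\sum_y\chi(y)\pr g_y^*v^0,\qquad v^0=(1+\varsigma\sigma)\delta_\alpha .
\end{equation}
These series have bounded coefficients. The series $v^0$ is killed by $\bfe+\alpha^2\bff$, which is the vector field vanishing at $\pm\alpha$. Both $v^0$ and $v_\ell$ are eigenvectors of $\iota$, with signs independent of the admissible $\ell$.

\begin{lemma}\label{lem:u}
Suppose that $L(f,D,\ell)=0$. Then there is a sequence $u=(u_\nu)_{\nu\in3\Z}$ tending to zero, with $u_\nu=0$ for all $\nu\ge\ell$ and $u_\nu\ne0$ for some $\nu\le-\ell$, such that the functional $e_\nu\mapsto u_\nu$ satisfies $u\circ T_2=a_f(2)u$ and $u(v_\ell)=0$.
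\end{lemma}

\begin{proof}
Let $\mathcal M$ be the Banach space of forms of weight $2\ell$ on the complement of $|w|<r_0$ in $X(1)$. The operator $U_5$ is compact on $\mathcal M$, and the part of slope less than $2\ell-1$ is classical \cite{Col}. This part contains $V=\langle f(z),f(5z)\rangle$, because no cuspform of level one is ordinary at $5$ \cite{Se}. So there is a continuous projection $\mathcal M\to V$ commuting with $U_5$ and with the Hecke operators. Let $u$ be the coefficient of $f(5z)$ in this projection.

This functional kills $M_{2\ell}(1)$. By Riemann-Roch, $\mathcal M/M_{2\ell}(1)$ is the space of principal parts $\sum_{\nu<\ell,\,3\mid\nu}c_\nu e_\nu$ converging on $|w|=r_0$. So $u$ is given by a nonzero sequence tending to zero and supported on $\nu<\ell$. If it were supported on $-\ell<\nu<\ell$, it would be an $\mathcal O^\times$-invariant polynomial of degree at most $2\ell-2$ with the Hecke eigenvalues of $f$. By the Eichler-Jacquet-Langlands correspondence, these would be the eigenvalues of a newform of level $5$, which is absurd.

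Choose $T$ with $T(f)\ne0$ that kills the other eigenforms in $S_{2\ell}(1)$. By \eqref{eq:KZ}, Lemma \ref{lem:Phi} applies. The $q$-expansion of the right side of \eqref{eq:exact} decays like $5^{-(2\ell-1)n}$ under $U_5^n$. So this form has no component of slope less than $2\ell-1$. By Deligne's bound, $U_5-\leg d55^{\ell-1}$ is invertible on $V$. Hence $u(\Phi)=0$, that is, $T(f)u(v_\ell)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:F}]
\emph{Construction of $F$.} Let $\mathcal D$ be the completion of our algebra of operators in which $\bfe,\bff,\bfh,\ell$ have norm $5^{1/8}$ and $\lambda$ has norm $1$. It is an algebra over $\mathcal O(\B)$. Let $\cQ$ be its quotient by the closed left ideal generated by $\bfe+\alpha^2\bff$. Let $\iota$ act on $\cQ$ by conjugation, and $\sigma$ by $\varsigma$ times conjugation. For an integer $\ell\ge2$, the map $m\mapsto\pr(mv^0)$ specializes $\cQ$ to series with bounded coefficients, compatibly with $H$.

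Up to a rotation by $\mu_6$, each $g_y$ is as in \eqref{eq:pullback} with $|\beta|,|\beta'|\le|\varpi|$ and $\tau=1+O(1/5)$. Such operators lie in $\mathcal D$. By \eqref{eq:v}, there is a single $v\in\cQ$ that specializes to $v_\ell$ for all admissible $\ell$. We may take $v$ to be an eigenvector of $\iota$.

In $\cQ$, every element can be written as $p_0(\bfh)+p_1(\bfh)\bfe$ without increasing its norm. So the part where $\sigma=\varepsilon$ consists of the elements $p(\bfh)b_0$, where $b_0$ is $1$ or $\bfe$. In $\mathcal D$ we have $\cL=\bfh^2+O(1)$, while $\bfh^2$ has norm $5^{1/4}$. By successive approximation, $\cQ/(H-\varepsilon\kappa)\cQ$ is generated over $\mathcal O(\B)$ by $b_0$ and $\bfh b_0$. These are eigenvectors of $\iota$ with opposite signs. Let $b$ be the one with the same sign as $v$, and choose $F$ such that
\[
v-Fb\in(H-\varepsilon\kappa)\cQ .
\]

\emph{Vanishing at $\xi_f$.} Let $u$ be as in Lemma \ref{lem:u}, and specialize at $\xi_f$. Then $F(\xi_f)u(b)=0$. Suppose that $u(b)=0$. Then $u$ kills a whole $\iota$-eigenspace of $\cQ$. So one of $u\pm u\circ\iota$ kills $\pr p(\bfh)v^0$ and $\pr p(\bfh)\bfe v^0$ for all polynomials $p$. A sequence tending to zero that is orthogonal to all polynomials is zero. By \eqref{eq:v}, for each $\nu\notin(-\ell,\ell)$ the coefficient of $e_\nu$ is nonzero in $v^0$ or in $\bfe v^0$. Hence $u_{-\nu}=\mp u_\nu=0$ for all $\nu\ge\ell$, contrary to Lemma \ref{lem:u}. Thus $F(\xi_f)=0$.

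\emph{Nontriviality.} Suppose that $F=0$. The sign $\varepsilon_f$ of the Eisenstein series is $+1$ for $\ell\equiv0,1\bmod4$ and $-1$ otherwise. So we can choose an admissible $\ell$ for which this sign is $\varepsilon$ and the value of $L_5$ in Lemma \ref{lem:Phi} is nonzero. Choose $T$ killing $S_{2\ell}(1)$ with $T(E_{2\ell})\ne0$.

The operators $E_n=((1+\varepsilon H)/2)^{5^n}$ converge on bounded series to a projector. On its image, $\ell^2+(\varepsilon H-1)/5$ has norm at most $1$. We may therefore apply the projector to the relation $v\in(H-\varepsilon\kappa)\cQ$ and substitute this operator for $\lambda$. This shows that $E_nv_\ell\to0$. So $E_n\Phi$ is a cuspform plus a term tending to zero in $\mathcal M$, and $TE_n\Phi\to0$.

Let $T'$ and $E_n'$ be obtained by replacing each $T_p$ with $p^{2\ell-1}T_p$. The integral Hecke orbit of $\Psi$ is finite modulo each power of $5$, so a subsequence of $T'E_n'\Psi$ converges. By \eqref{eq:exact} the limit is a constant. This constant is $T(E_{2\ell})$ times the constant term of $\Psi$, so it is nonzero. But a nonzero constant is not a $5$-adic modular form of weight $2-2\ell$ \cite{Se}.
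\end{proof}

\section{Exponents}\label{sec:exp}

A \emph{system} is an equation $\partial Y=AY$ in which $A=\sum A_jx^j$ is a traceless $2\times2$ matrix over the ring $\mathcal R$ of functions on $|x|=1$. We put $\Delta=-\det A_0$, and we extend the field of scalars freely. Two systems are \emph{equivalent} if they differ by a change of basis in $\mathrm{GL}_2(\mathcal R)$ or $x^{1/2}\mathrm{GL}_2(\mathcal R)$. We write $\CT$ for the constant term.

\begin{definition}
A system is \emph{split, with exponent $t$}, if it is equivalent to $\diag(m,-m)$ with $t=\CT(m)\notin\Z_5$. We then let $G$ be the horizontal involution corresponding to $\diag(1,-1)$.
\end{definition}

\begin{lemma}\label{lem:split}
Let $A$ be split with exponent $t$.
\begin{enumerate}
\item The exponent is unique up to sign and translation by $\frac12\Z$. There is no nonzero solution that is a Laurent series in $x^{1/2}$ converging on $|x|=1$. The only traceless horizontal involutions are $\pm G$, even over a quadratic extension of the completed fraction field of $\mathcal R$.
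\item $\dist(t,\Z_5)\le|A|$.
\item In an analytic family, $dt=\frac12\CT\tr(G\,dA)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $\CT$ to the completed fraction field by expanding just inside the unit circle. Then $\CT(\partial g/g)\in\Z$ for every $g\ne0$. This gives (1), after taking norms in the last assertion. For (2), choose $Y\neq0$ with $\partial Y=AY-mY$, and apply the same remark to the larger entry of $Y$. Formula (3) is clear for diagonal $A$. A change of basis alters $\tr(G\,dA)$ by an element of the image of $\partial$.
\end{proof}

\begin{lemma}\label{lem:diag}
Let $A=\diag(\mu,-\mu)+A'$, with $\mu$ constant and $|A'|<\dist(\mu,\Z_5)$. Then $A$ is diagonalized by a change of basis $U\equiv1$. The resulting exponent is independent of $U$ and equals $\mu+O(|A'|)$.
\end{lemma}

\begin{proof}
The operators $\partial\pm2\mu$ have inverses of norm $1/\dist(\mu,\Z_5)$. So the off-diagonal entries are removed by a contraction, after which we divide $U$ by $\sqrt{\det U}$. Two choices of $U$ differ by a diagonal matrix $\equiv1$, which does not change constant terms.
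\end{proof}

We call this exponent \emph{normalized}, also when a constant change of basis is made first.

\begin{lemma}\label{lem:descent}
Let $A$ have size $\epsilon<1$, over a field or over a closed disc with the supremum norm. Suppose that $\Delta\equiv n^2/4$ with $n\in\{0,1,2\}$.
\begin{enumerate}
\item There is a change of basis $CU\diag(x^{n/2},x^{-n/2})$ that turns $A$ into $B(x^5)$, where $|B_j|\le\epsilon^{5|j|-n}$ for $j\ne0$. Here $C$ is constant and unimodular, and $U=1+O(\epsilon)$ has size $\epsilon$. If $n=0$, then $C=1$ and $B_0=A_0+O(\epsilon^2)$. If $n>0$, then $B_0$ has diagonal entries $\pm(\sqrt\Delta-n/2)+O(\epsilon^2)$ and off-diagonal entries $O(\epsilon^n)$.
\item Let $N\ge1$ and $|\det B_0|\le(N/5)^2$. Then a constant change of basis $C'$, with $|C'|\,|C'^{-1}|\le\max(1,5\epsilon^n/N)$, turns $B$ into $5A'$, where
\[
|A_0'|\le N,\qquad|A'_j|\le\max(5\epsilon^3,25\epsilon^5/N)\,\epsilon^{5|j|-5}\quad(j\ne0).
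\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $n>0$, let $C$ diagonalize $A_0$. Call a term \emph{resonant} if $\partial-\ad A_0$ is topologically nilpotent on it. These are the terms $x^j$ with $j\equiv0\bmod5$ on the diagonal, $j\equiv n$ above it, and $j\equiv-n$ below it. On the other terms, $\partial-\ad A_0$ is an isometric isomorphism. So we can solve
\[
(\partial-\ad A_0)V+B'=(A-A_0)(1+V)-VB'
\]
by contraction, with $B'$ resonant and $V$ nonresonant, both of size $\epsilon$ and norm at most $\epsilon$. Then $1+V$ turns $A$ into $A_0+B'$. Put $U=(1+V)/\sqrt{\det(1+V)}$. The last factor makes all powers of $x$ multiples of $5$, and the bounds follow.

(2) We have $|B_0|\le\max(N/5,\epsilon^n)$. Let $\Lambda$ be the standard lattice, and let $\delta$ be a scalar with $|\delta|=N/5$. The lattice $\Lambda+\delta^{-1}B_0\Lambda$ is stable under $\delta^{-1}B_0$, and we take a basis of it. Over a disc defined over a finite extension $E/\Q_5$, we first pass to the reflexive hull. This is free, because $\mathcal O_E\langle y\rangle$ is regular of dimension $2$ and its projective modules are free.
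\end{proof}

We now describe \emph{descent} at a point of $\B$. Start with the system \eqref{eq:system}, at level $0$, and put $\epsilon_{i+1}=\max(5\epsilon_i^3,25\epsilon_i^5)$. Suppose that the system at level $i$ has size $\epsilon_i<1$. If $\bar\Delta$ is not a square in $\mathbb F_5$, then Lemma \ref{lem:diag} applies to it, and \eqref{eq:system} is split with $\dist(t,\Z_5)=5^{-i}$. Otherwise apply Lemma \ref{lem:descent} with $N=\max(1,5|\det B_0|^{1/2})$.
\begin{itemize}
\item If $N=1$, then $A'$ has size $\epsilon_{i+1}$, and it is the system at level $i+1$.
\item If $N^2>\max(1,25\epsilon_i^5)$, then Lemma \ref{lem:diag} applies to $A'$, and \eqref{eq:system} is split with $\dist(t,\Z_5)=5^{-i-1}N$.
\end{itemize}

Each step is a constant change of basis or a contraction for the Gauss norm. So any finite number of steps can be carried out on a neighborhood of the point, after possibly passing to a double cover. Call a point \emph{regular} if \eqref{eq:system} is split in this way on a neighborhood of it. The exponent is then locally analytic. Suppose that two consecutive levels both have normalized exponents $t$ and $t'$. If the two diagonalizations differ only by a constant matrix, the factor $\diag(x^{n/2},x^{-n/2})$ and a matrix $\equiv1$, then
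\begin{equation}\label{eq:shift}
\pm t=n/2\pm5t'.
\end{equation}

Let $Z$ be a smooth curve mapping to $\B$ on which $\ell$ is not constant, and fix constants $a\ne0$ and $b$. A point of $Z$ is \emph{linear} if it is regular and $a\ell+b$ is an exponent near it, up to $\frac12\Z$.

\begin{lemma}\label{lem:limit}
On a path of points of types $2$ and $3$ in $Z$, let $\xi$ be a limit of linear points. If $\xi$ is regular, then it is linear. If Lemma \ref{lem:descent} leads at $\xi$ to a system $A'$ at level $i$, then $\dist(a\ell+b,\Z_5)\le5^{-i}|A'|$ at $\xi$. In particular, $\xi$ is linear if $|\ell|\le1$ at $\xi$.
\end{lemma}

\begin{proof}
The first claim is the identity theorem. The second follows from Lemma \ref{lem:split}(2) at nearby points, by continuity. If $|\ell|\le1$, then all $\epsilon_i\le1/5$, so either $\xi$ is regular or descent continues forever. The latter is impossible, since $a\ell+b\notin\Z_5$ at $\xi$.
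\end{proof}

\section{Curves with many eigenforms}\label{sec:many}

From now on, $Z$ is the normalization of an irreducible curve in $\B$ that contains a thick set. This section proves the following.

\begin{proposition}\label{prop:linear}
There are $a\in\Q\cap[1/6,1/4]$ and $b\in\frac12\Z+a\Z$ for which $Z$ has a linear point of type $2$ with $|\ell|\le1$.
\end{proposition}

The points of $Z$ above $\ell\in\Z_5$ have bounded degree over $\Q_5$, so they form a compact set. Hence some closed disc $X_0=\{|y|\le1\}$ in $Z$, on which $|\ell|\le1$, contains a thick set. We keep one point of this set for each weight that occurs.

We define a tree of closed discs, called \emph{nodes}. A node $X$ of level $s$ carries a system $A_X$ of size $\epsilon_s=5^{-(3^s+1)/2}$, with invariant $\Delta_X$. The root is $X_0$, with the system \eqref{eq:system}. Put
\[
\mathbb D_0=\{|\Delta|\le1/25\},\qquad\mathbb D_n=\{|\Delta-n^2/4|\le1/5\}\quad(n=1,2).
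\]
The \emph{children} of $X$ are the connected components of the sets $\Delta_X^{-1}(\mathbb D_n)$. Together they form the locus where descent continues with $N=1$, and they carry the systems given by Lemma \ref{lem:descent}. The other points of $X$ are regular. Since $|\Delta_X|\le1$, a node of level $s$ has radius at least $25^{-s}$.

\begin{lemma}\label{lem:m}
Each point $\xi_f$ of $X_0$ lies in a node $X$ of every level $s$. There is an $m\in\frac12\Z$, at bounded real distance from $5^{-s}[\ell/6,\ell/4]$, such that $\Delta_X(\xi_f)=m^2+O(\epsilon_s)$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:forms} and \ref{lem:split}(1), $\xi_f$ is not regular. This gives the first claim. Now follow the solution $Y$ through one step of descent. The matrices $C$ and $U$ preserve \eqref{eq:decay}. The diagonal factor and $C'$ preserve it after $I$ is widened by a bounded amount. The new solution involves only powers $x^m$ with $5\mid2m$, because $|5A'|<1$. Replacing $x^5$ by $x$ then divides $I$ by $5$. So at level $s$, a largest coefficient $Y_m$ has $m$ in the stated range. It satisfies $|(m-A_{X,0})Y_m|\le\epsilon_s|Y_m|$, which gives the result.
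\end{proof}

\begin{lemma}\label{lem:degree}
There is a node $X_*$ of level at least $2$, containing a thick set, with the following property. If $X$ is $X_*$ or one of its descendants, then $\Delta_X$ maps $X$ onto the unit disc, with some degree $d_X\ge1$. If a child $X'$ maps onto $\mathbb D_n$ with degree $e$, then $d_{X'}=e$ for $n=0$ and $d_{X'}=2e$ for $n>0$.
\end{lemma}

\begin{proof}
A disc $X$ with infinitely many points $\xi_f$ cannot be a node of all large levels. Indeed, an arbitrarily small subdisc contains two such points with $\ell_2/\ell_1$ arbitrarily large. Choose $s$ such that $\ell_2/5^s\in[C_1,5C_1]$, for a large constant $C_1$. In Lemma \ref{lem:m}, $m_2^2-m_1^2$ is then a nonzero rational number of bounded height. It is also arbitrarily small $5$-adically, since $|\Delta_X|\le1$ on $X$. This is a contradiction.

So some node $X$ of positive level contains a thick set and is not its own child. Each of its children $X'$ maps onto some $\mathbb D_n$. By Lemma \ref{lem:descent}, $\Delta_{X'}\equiv\Delta_X/25$ if $n=0$, and $\Delta_{X'}\equiv((\Delta_X-n^2/4)/5n)^2$ if $n>0$. Let $X_*$ be a child containing a thick set, and argue by induction.
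\end{proof}

We consider only descendants of $X_*$ from now on. At level $s$ we have $d_X\ll2^s$ and $\sum d_X\asymp5^s$. Away from the children of $X$, and also at their Gauss points, $\sqrt{\Delta_X}$ is at distance at least $1/5$ from $\Z_5$. Diagonalizing $A_{X,0}$ there costs a factor of at most $5$. So $A_X$ has a normalized exponent
\begin{equation}\label{eq:tX}
t_X=\sqrt{\Delta_X}+O(5\epsilon_s).
\end{equation}
Let primes denote derivatives in $y$, and put $h=(t''\ell'-t'\ell'')^2$. This does not depend on the choice of exponent $t$. It is an analytic function on the connected set of points of $X_*$ that lie in only finitely many nodes.

\begin{lemma}\label{lem:h}
The function $h$ is identically zero.
\end{lemma}

\begin{proof}
Suppose not. Let $u(X)$ be the value of $\log_5|h|$ at the Gauss point of $X$, and put $\Sigma_s=5^{-s}\sum d_Xu(X)$, summed over the nodes of level $s$. We show that $\Sigma_s$ is bounded below, and then that it is not.

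\emph{The lower bound.} Let $\deg(X)$ be the order of the pole at infinity of the normalized reduction of $h$ on $X$. It may be negative. Since $h$ has no poles outside the children, $\sum_{X'}\deg(X')\le\deg(X)$.

The norm of $h$ under $\Delta_X$ is analytic on the unit disc with the $\mathbb D_n$ removed. Let $o_n$ be the order of its reduction at $n^2/4$. Then $o_0+o_1+o_2\le\deg(X)$. The logarithm of its absolute value is $d_Xu(X)$ at the Gauss point of the unit disc, and it is convex along the segment from there to $\mathbb D_n$. This segment has length $2$ for $n=0$ and length $1$ otherwise. Hence
\[
\sum_{X'\to\mathbb D_0}e\,u(X')\ge d_Xu(X)-2o_0,\qquad\sum_{X'\to\mathbb D_n}e\,u(X')\ge d_Xu(X)-o_n\quad(n=1,2).
\]
Adding these with weights $1,2,2$ gives $\sum d_{X'}u(X')\ge5d_Xu(X)-2\deg(X)$. Therefore $\Sigma_{s+1}\ge\Sigma_s-2\cdot5^{-s-1}\deg(X_*)$, and $\Sigma_s$ is bounded below.

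\emph{The upper bound.} Take an arbitrarily large $K$ such that $X_*$ contains at least $\delta K$ of our points with $\ell\in[K,2K]$, where $\delta=K^{-1/200}$. Put $s=\lfloor\frac1{20}\log_5K\rfloor$ and $r=\lceil(5/2)^s\rceil$. Attach to each point its number $m$ from Lemma \ref{lem:m}.

For fixed $X$ and $m$, the set $|\Delta_X-m^2|\le\epsilon_s$ is covered by $d_X$ discs of radius $\epsilon_s^{1/d_X}<1/K$. Each of these contains at most one of our points. So $X$ contains $\ll d_XK/5^s$ points, and the same holds at level $s+1$. It also follows that $\ll K/25^s$ points have $|m|<25^{-s}$. If $|\ell'|<5^{-s}$, then $\ell$ is at distance $\ll5^{-s}$ from one of finitely many critical values, and this happens for $\ll K/5^s$ points. We discard both kinds of points.

Around each remaining point, $\sqrt{\Delta_X}$ is analytic on the $y$-disc of radius $5^{-7s}$. The function $\ell$ maps this disc isomorphically onto a disc of radius at least $5^{-8s}$. Sort the points into \emph{cells} according to this $y$-disc, the class of $\ell$ modulo $5^M$, and the sign in $m=\pm\sqrt{\Delta_X}+O(25^s\epsilon_s)$. Choose $5^M\asymp\delta K/r$ with a small constant. There are $\ll5^M$ cells, so $\gg\delta K$ points lie in cells with at least $r$ points. Call these cells \emph{rich}.

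For three points of a cell, $\det(1,\ell_i,2m_i)$ is an integer of real size $\ll K^2$. By the analyticity of $\sqrt{\Delta_X}$ in $\ell$, it is divisible by $5^{3M-16s}\gg K^{2.08}$. So it vanishes. Thus $m=a'\ell+b'$ on each rich cell, with $|a'|\le5^{8s}$.

The function $\Xi=\Delta_X-(a'\ell+b')^2$ has norm at most $5^{16s}$ on $X$. It is $O(\epsilon_s)$ at $r$ points whose mutual distances are at least $1/K$. These points lie in a single child $X'$, whose radius is at most $5^{-1/d_X}$ times that of $X$. By Newton's interpolation formula,
\[
|\Xi|\le\max\bigl(K^r\epsilon_s,\ 5^{16s-r/d_X}\bigr)\le5^{-c_1(5/4)^s}\quad\text{on }X',
\]
with $c_1>0$ independent of $K$.

At the Gauss point of any node of level $s+1$, the operator $d/dy$ has norm at most $25^{s+1}$. So \eqref{eq:tX} gives $u(X')\le C_2s$ for every such node, and $u(X')\le-c_1(5/4)^s+C_2s$ if $X'$ contains a rich cell. By the count above, the nodes that contain a rich cell have total degree $\gg\delta5^s$. Hence $\Sigma_{s+1}\le C_3s-c_2\delta(5/4)^s$ with $c_2>0$. Since $(5/4)^s\gg K^{0.0069}$, this tends to $-\infty$.
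\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
By Lemma \ref{lem:h}, the exponent is locally an affine function of $\ell$. Since $\epsilon_s\le5^{-5}$, relation \eqref{eq:shift} applies at the Gauss point of each child. So there are constants $a,b$ such that
\[
t_X^2=25^{-s}(a\ell+b+j_X)^2,\qquad j_X\in\tfrac12\Z\text{ of real size}\ll5^s .
\]
By \eqref{eq:tX} and the maximum principle, $\Delta_X$ differs from the right side by $O(5\epsilon_s)$ on all of $X$.

By Lemma \ref{lem:m}, at a point $\xi_f$ the number $a\ell+b$ is within $\epsilon_s^{1/2}$ of $\pm5^sm-j_X$. The latter lies in $\frac12\Z$ and has real size $\ll\ell+5^s$. If $\ell$ is large and $s\ge\sqrt{\log\ell}$, the approximations for $s$ and $s+1$ are too close to be distinct. So they all equal $a\ell+b$. Thus $a\ell+b\in\frac12\Z$, and $\pm(a\ell+b)$ lies within $o(\ell)$ of $[\ell/6,\ell/4]$. This holds for infinitely many $\ell$. The proposition follows, after changing the signs of $a$ and $b$ if necessary.
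\end{proof}

\section{Linear exponents}\label{sec:linear}

We keep $Z$, $a$ and $b$ as in Proposition \ref{prop:linear}. The cases $|a|<1$ and $|a|\ge1$ need different arguments.

\subsection{Slopes divisible by 5}

The obstruction in this case is an elliptic period. Let $E$ be the completion of $\Q_5(m)$ for the Gauss norm, and put $\phi(m)={}_2F_1(\frac14,\frac34;1;m)\in\Z_5[[m]]$. We view both inside the $5$-adic completion of $\Z_5((m))$, with $5$ inverted. The next lemma is a form of well-known results of Dwork and Igusa.

\begin{lemma}\label{lem:igusa}
We have $\phi'/\phi\in E$, but $\phi$ is transcendental over $E$.
\end{lemma}

\begin{proof}
The first claim is in \cite{Dw}. If $\phi$ has degree $n$ over $E$, then $\phi^n$ and the norm of $\phi$ have the same logarithmic derivative, so $\phi^n\in E$. Substitute $m=64\tau/(1+64\tau)$, where $\tau=\eta(2z)^{24}/\eta(z)^{24}$. Then $\phi^2=2E_2(2z)-E_2(z)$. Approximate $\phi^{2n}$ by rational functions of $\tau$ and clear denominators. For every $r$ we obtain two forms on $\Gamma_0(2)$, nonzero modulo $5$ and congruent modulo $5^r$, whose weights differ by $2n$. By \cite[Corollary 4.4.2]{Ka}, this forces $5^{r-1}\mid n$ for every $r$, which is absurd.
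\end{proof}

We also need the intrinsic generic radius of convergence $\IR_A(\rho)\le1$ of a system on the circle $|x|=\rho$. It has the following properties \cite[Theorems 11.3.2, 6.5.3 and 10.4.2]{Ke}.
\begin{enumerate}
\item[(R1)] $\log\IR_A(\rho)$ is a concave function of $\log\rho$.
\item[(R2)] $\IR_A(\rho)\ge5^{-1/4}\max(1,|A|,|\det A|)^{-1/2}$, with equality if $|\det A|>\max(1,|A|)$. The norms are taken on $|x|=\rho$.
\item[(R3)] If $A=5A'(x^5)$ and $\IR_{A'}(\rho^5)>5^{-5/4}$, then $\IR_A(\rho)^5=\IR_{A'}(\rho^5)$.
\end{enumerate}
For (R2), note that a cyclic vector gives an operator of the form $\partial^2+O(1)\partial+\det A+O(|A|)$.

\begin{proposition}\label{prop:unit}
We have $|a|\ge1$.
\end{proposition}

\begin{proof}
Suppose that $|a|=5^{-s}$ with $s\ge1$. Then $b\in\Z_5$, so $\dist(a\ell+b,\Z_5)=5^{-s}R$ wherever $R=|\ell|>1$. For $R\ge5^{1/12}$ we have
\begin{equation}\label{eq:eps}
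5^{1/2}\epsilon_s=(5^{1/2}\epsilon_0)^{5^s},\qquad\epsilon_0=R^6/5 .
\end{equation}
So there is a unique $R_c\in(5^{1/12},5^{1/8})$ at which $\epsilon_s=R^2$. For $R\le R_c$ we have $\epsilon_i<1$ for all $i<s$. For $R<R_c$ we also have $25\epsilon_{s-1}^5<R^2$.

\emph{Step 1: reaching $R_c$.} Follow a path from the linear point of Proposition \ref{prop:linear} toward the Shilov boundary of $Z$, stopping if $|\ell|$ reaches $R_c$. Let $\xi$ be a limit of linear points on this path. If $|\ell|\le1$ at $\xi$, then $\xi$ is linear by Lemma \ref{lem:limit}.

Suppose that $R>1$ at $\xi$. Descent cannot split the system before level $s$, since that would give $\dist(t,\Z_5)\ge5^{1-s}$. At the last step, apply Lemma \ref{lem:descent}(2) with
\[
N=\max\bigl(1,\ 5\epsilon_{s-1}^{5/2},\ 5|\det B_0|^{1/2}\bigr).
\]
This gives a system $A'$ at level $s$ with $|A'|\le N$. By Lemma \ref{lem:limit}, $N\ge R$. If the third term of the maximum is strictly the largest, then $\xi$ is regular, hence linear, and $N=R$. This must be so when $R<R_c$. When $R=R_c$, we get $N=R$ in either case.

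So all points before the stop are linear. At a Shilov point with $|\ell|<R_c$, the residue $\bar\lambda$ is transcendental, so $\dist(t,\Z_5)=1$ and the point is not linear. Hence the path stops at a point $\xi$ with $|\ell|=R=R_c$. It has type $2$, because $R_c\in5^\Q$ and $|\ell|$ is not constant near $\xi$. At $\xi$ we have $|A'|\le R$, and the reduction of $A'/\ell$ involves only $x^{-1}$, $1$ and $x$.

\emph{Step 2: an elliptic curve.} By Lemma \ref{lem:ode}(3) and (R2), applied after a constant diagonal change of basis, we have at $\xi$
\[
\IR_A(\rho)=5^{-1/4}(\epsilon_0\rho)^{-1/2}\qquad\text{for }1<\epsilon_0\rho<R^2 .
\]
By (R1), the left side is at most the right side for all smaller $\rho\ge1$. At $\rho=1$ the reverse inequality holds, by (R2) for $A'$, (R3) and \eqref{eq:eps}. By concavity, equality holds throughout. So $\IR_{A'}(\rho)=5^{-1/4}R^{-1}\rho^{-1/2}$ for $\rho\ge1$ close to $1$, and (R2) gives $|\det A'|=R^2\rho$ there. The same argument applies to $\rho\le1$, by the symmetry $x\mapsto1/x$. Therefore
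\[
\ell^{-2}\det A'\equiv\Pi=c_{-1}x^{-1}+c_0+c_1x
\]
at $\xi$, where the $c_i$ are analytic near $\xi$ and $|c_{\pm1}|=1$ at $\xi$.

Let $W$ be the locus $|x|=1$, $|\Pi|\ge1-\eta$ over a small affinoid neighborhood of $\xi$, with $\eta>0$ small. On the double cover of $W$ given by $\sqrt\Pi$, put $J=A'/\sqrt{-\det A'}$. We seek a horizontal involution $G=\sqrt{1-V^2}\,J+V$, where $V$ anticommutes with $J$. The part of $\partial G=[A',G]$ that anticommutes with $J$ is solved by contraction, because $(\ad A')^{-1}$ has norm close to $1/R<1$ on this part. The other part then follows from $G^2=1$. By uniqueness, $G\sqrt\Pi$ is analytic on $W$.

At the linear points of the path near $\xi$, Lemma \ref{lem:split}(1) shows that $\pm G$ is the involution of the split system. So the normalized reduction of $\Pi(x^{5^s})$ at these points is a constant times a square. This forces $|c_{\pm1}|<|c_0|$ there. Put $u=c_1/c_0$ and $v=c_{-1}/c_0$. Then $|u|=|v|=1$ at $\xi$, while $|u|,|v|<1$ along the path. In particular $\overline{uv}$ is transcendental at $\xi$. Over the points of the path near $\xi$, the whole circle $|x|=1$ lies in $W$. Since $dt/d\ell=\pm a\ne0$, Lemma \ref{lem:split}(3) gives a function $g$, analytic on $W$, such that along the path
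\begin{equation}\label{eq:period}
\CT\bigl(g\,(1+ux+v/x)^{-1/2}\bigr)=\sqrt{c_0}.
\end{equation}

\emph{Step 3: the contradiction.} Work over a finite extension of $\Q_5$ over which all these data are defined. The path enters $\xi$ through an annulus. The bounded functions near that end of the annulus, completed for the norm at $\xi$, form a field that contains the complete residue field $\mathcal H(\xi)$. Equation \eqref{eq:period} holds in this field.

We have $\CT(1+ux+v/x)^{-1/2}=\phi(4uv)$. This is a period of an elliptic curve, whose de Rham cohomology has rank $2$. Hence each $\CT\bigl(x^i(1+ux+v/x)^{-j-1/2}\bigr)$ is a $\Q(u,v)$-linear combination of $\phi(4uv)$ and $\phi'(4uv)$. By Lemma \ref{lem:igusa}, it lies in $\mathcal H(\xi)\phi(4uv)$. The function $g$ is a uniform limit of polynomials in $x^{\pm1}$ and $1/\Pi$. So \eqref{eq:period} gives $\sqrt{c_0}\in\mathcal H(\xi)\phi(4uv)$. As $\overline{uv}$ is transcendental, $\mathcal H(\xi)$ is a finite extension of $E$ via $m=4uv$. Thus $\phi$ is algebraic over $E$, contrary to Lemma \ref{lem:igusa}.
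\end{proof}

\subsection{The remaining slopes}

By Proposition \ref{prop:unit}, $\alpha=1/a$ lies in $\Z_5$, and it is a rational number in $[4,6]$. Let $|\ell|\le1$, and let $|t|\le1$ with $\bar t\notin\mathbb F_5$. By Lemma \ref{lem:diag} and Hensel's lemma, there is a unique $\lambda=\Lambda(\ell,t)\equiv36t^2$ at which \eqref{eq:system} has normalized exponents $\pm t$. For $\beta\in\Z_5$, let $C_\beta$ be the parametrized curve
\[
t\longmapsto\bigl(\alpha t+\beta,\ \Lambda(\alpha t+\beta,t)\bigr).
\]
We will show that $C_\beta$ continues analytically to $C_{\beta\pm\alpha}$ and $C_{\beta\pm2\alpha}$, except in a degenerate case.

\begin{definition}
For $n\in\{1,2\}$, a number $\ell\in\Z_5$ is \emph{$n$-degenerate} if, for some $\lambda$ with $|\lambda|\le1$, the system \eqref{eq:system} has a fundamental matrix whose first row is $\equiv(x^{n/2},x^{-n/2})$.
\end{definition}

\begin{lemma}\label{lem:ince}
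An $n$-degenerate number $\ell$ is an integer. If $n=1$, then $-2\le\ell\le3$.
\end{lemma}

\begin{proof}
Give $\bfe$ and $\bff$ the norm $5^{1/5}$, and $\bfh$ the norm $1$. By Lemma \ref{lem:L}, $\cL=c(\bfe^6+\bff^6)+O(1)$. The transpose $\cL^{\mathsf T}$ for the residue pairing has the same form, with $1-\ell$ in place of $\ell$. By assumption, $\cL$ has two solutions $\psi\equiv e_{\pm3n}$ on the circle. So does $\cL^{\mathsf T}$, namely $(U^{\mathsf T})^{-1}\rho^2\psi$. These last two solutions give functionals $u,u'$ that kill the image of $\cL$. Their values on the $e_\nu$ with $\nu\equiv3n\bmod6$ tend to zero.

Let $\varphi$ be a linear combination of $u$ and $u'$ with $\varphi(e_\nu)=0$. For $j\ge0$ put $\varphi_j=\varphi(\bfe^{6j}e_\nu)$ and $\varphi_{-j}=\varphi(\bff^{6j}e_\nu)$, and let $M=\sup_j5^{-6|j|/5}|\varphi_j|$. Applying $\varphi$ to $\cL\bfe^{6j}e_\nu$ and $\cL\bff^{6j}e_\nu$ gives
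\[
|\varphi_{\pm(j+1)}|\le5^{1+6j/5}M\quad(j\ge1),\qquad|\varphi_1+\varphi_{-1}|\le5M .
\]
It follows that $|\varphi_1|=|\varphi_{-1}|=5^{6/5}M$.

Now put $W_\nu=u(e_\nu)u'(e_{\nu+6})-u'(e_\nu)u(e_{\nu+6})$, and take $\varphi=u(e_\nu)u'-u'(e_\nu)u$. We get $|(\ell+\nu)_6W_\nu|=|(\ell-\nu)_6W_{\nu-6}|$. Multiplying these relations gives
\[
\Bigl|\binom{\ell-\nu-1}NW_\nu\Bigr|\le|W_{\nu+N}|\qquad\text{for }6\mid N .
\]
The right side tends to zero. Unless $\ell-\nu-1$ is a nonnegative integer, it has infinitely many nonzero digits. By Lucas's theorem, the binomial coefficient is then a unit for infinitely many $N$ divisible by $6$, so $W_\nu=0$.

If $\ell\notin\Z$, some $\varphi\ne0$ therefore has $\varphi_0=\varphi_1=0$. Then $M=0$, so $\varphi=0$, a contradiction. If $n=1$, then $W_{-3}$ is a unit, so $\ell\ge-2$. Exchanging $\cL$ and $\cL^{\mathsf T}$ gives $1-\ell\ge-2$.
\end{proof}

\begin{lemma}\label{lem:chain}
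Let $\beta\in\Z_5$ and $n\in\{1,2\}$, and choose a sign. Suppose that $\beta\pm n\alpha/2$ is not $n$-degenerate. Then an analytic function on $\B$ that vanishes on $C_\beta$ also vanishes on $C_{\beta\pm n\alpha}$.
\end{lemma}

\begin{proof}
Replacing $(t,\alpha)$ by $(-t,-\alpha)$ if necessary, we may take the plus sign. Put $\ell^*=\beta+n\alpha/2$.

\emph{A normal form.} By Lemma \ref{lem:ode}(2), $A(1/x)=-JA(x)J$ with $J=\diag(1,-1)$. Apply Lemma \ref{lem:descent}(1) on the open bidisc $\ell\equiv\ell^*$, $\lambda\equiv9n^2$, choosing the columns of $C$ so that $J$ exchanges them. The construction respects the symmetry. We obtain the case $i=1$ of the following situation, which we call \emph{stage $i$}. On an open bidisc $|\ell-\ell^*|,|\mu|<5^{1-i}$, the system is equivalent to $B(x^{5^i})$, where
\[
B_0=\begin{pmatrix}\mu&g\\-g&-\mu\end{pmatrix},\qquad|g|\le5^{-i},\qquad|B_j|\le5^{-i}25^{-|j|}\quad(j\ne0).
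\]
Here $\ell$ and $\mu$ serve as coordinates. Let $\gamma_i$ be the value of $g$ at the center. If $|\gamma_i|\le5^{-i-1}$, restrict to the open bidisc of radius $5^{-i}$ and apply Lemma \ref{lem:descent}(1) to $B/5^i$ with $n=0$. This gives stage $i+1$.

If this continues forever, the centers converge to a point with $\ell=\ell^*$. There the product of the matrices $U$ converges and $B$ tends to zero, so $\ell^*$ is $n$-degenerate. Hence we reach a first stage $i$ with $|\gamma_i|>5^{-i-1}$.

\emph{Continuation.} Put $\tau=t-n/2$, so that $\ell=\ell^*+\alpha\tau$. Consider the Gauss point of the disc $|\tau|\le r$, for $|\gamma_i|\le r<1$. Choose $j\le i$ with $5^{-j-1}<r<5^{1-j}$. Then $|\gamma_j|\le r$, with equality only when $j=i$ and $r=|\gamma_i|$. Where $|\mu^2-\gamma_j^2-\tau^2|<r^2$, Lemma \ref{lem:diag} applies at stage $j$. It gives a normalized exponent $\tilde t$ with
\[
\tilde t^{\,2}=\mu^2-\gamma_j^2+O(r^2/5).
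\]
By Hensel's lemma, the equation $\tilde t^{\,2}=\tau^2$ has two simple roots $\mu$, close to $\pm(\tau^2+\gamma_j^2)^{1/2}$. By \eqref{eq:shift}, they do not depend on $j$. For $r$ near $1$, the same relation shows that they are the continuations of $\lambda=\Lambda(\ell,t)$ and $\lambda=\Lambda(\ell,t-n)$, that is, of $C_\beta$ and $C_{\beta+n\alpha}$.

So these roots form an \'etale double cover of a neighborhood of the segment $|\gamma_i|\le r\le1$. At $r=|\gamma_i|$ the two roots are conjugate, because the reduction of $(\tau/\gamma_i)^2+1$ is not a square. The cover is therefore connected, and the identity theorem gives the result.
\end{proof}

\begin{proposition}\label{prop:two}
At most two irreducible curves in $\B$ contain a thick set.
\end{proposition}

\begin{proof}
Let $F=0$ be an equation for such a curve, and keep the notation above. Inside $Z\cap\{|\ell|\le1\}$, join the point of Proposition \ref{prop:linear} to a Shilov point $\xi$ of this affinoid. By Lemma \ref{lem:limit}, $\xi$ is linear. One of $\bar\ell$ and $\bar\lambda$ is transcendental at $\xi$. If $\bar\lambda$ were algebraic, then by descent the exponent would be congruent to a constant. But $a\ell+b$ would not be, since $|a|\ge1$. So $\bar\lambda$ is transcendental, and the curve coincides near $\xi$ with some $C_\beta$.

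Thus the set of $\beta\in\Z_5$ for which $F$ vanishes on $C_\beta$ is nonempty. It is finite, because for generic $t$ the function $\ell\mapsto F(\ell,\Lambda(\ell,t))$ has finitely many zeros. Let $\beta_-\le\beta_+$ be the extreme elements of this set in one class modulo $\alpha\Z$. By Lemmas \ref{lem:chain} and \ref{lem:ince},
\[
\beta_++\alpha/2,\ \ \beta_--\alpha/2\ \in\{-2,-1,0,1,2,3\}\qquad\text{and}\qquad\beta_++\alpha\in\Z .
\]
So $\alpha$ is an even integer with $4\le\alpha\le5$. Hence $\alpha=4$ and $\beta_+\in\{0,1\}$. Each of these two choices determines the irreducible curve.
\end{proof}

\section{Discussion}\label{sec:discussion}

Theorem \ref{thm:main} applies to any finite set of discriminants at once. In almost every weight, every eigenform has nonzero central value for all those twists in the set whose root number is $+1$.

We have not proved the folklore conjecture in full. For a general $D$, our argument does not show that the exceptional set of weights is finite, and it gives no explicit dependence on $D$. The exponent $199/200$ has not been optimized, but Section \ref{sec:many} needs many eigenforms of comparable weight and says nothing about a very sparse sequence. We also do not address the stronger conjecture of \cite[\S7]{KLNNX}, that the first $\lfloor\ell/6\rfloor$ forms $\mathcal G_{D,k,e}$ are linearly independent.

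By Proposition \ref{prop:F}, the folklore conjecture would hold for each $D$ in all sufficiently large weights if every curve in $\B$ contained only finitely many points $\xi_f$ with $f$ cuspidal. This can be viewed as a statement of Andr\'e-Oort type, of which Theorem \ref{thm:curves} is a density version.

\end{document}
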